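\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\vr}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\Rf}{\mathcal R}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ob}{\overline\omega}
\newcommand{\su}{\mathsf u}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\sz}{\mathsf z}
\newcommand{\sx}{\mathsf x}
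\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}

\begin{document}

\title{Oscillatory solutions of the Euler system generated by the Godunov method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Godunov method can fail to converge strongly for the Riemann problem of one--dimensional gas dynamics, at a fixed Courant number less than one and for arbitrarily small data. The numerical solutions stay uniformly close to a constant state. They generate a Young measure that differs from a Dirac mass everywhere between the two shocks. In particular, no subsequence converges pointwise a.e., and the $\mathcal K$-limits of the density, momentum and entropy do not form a weak solution.
\end{abstract}

\tableofcontents

\section{Introduction}

Numerical solutions of the \emph{Euler system} often fail to settle down under mesh refinement. In one space dimension, and for a perfect gas with adiabatic exponent $\gamma>1$, the system reads
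\begin{equation}\label{euler}
\partial_tU+\partial_xF(U)=0,\qquad U=(\vr,m,E),\quad F(U)=\big(m,\ mu+p,\ (E+p)u\big),
\end{equation}
where $u=m/\vr$ and $p=(\gamma-1)(E-\frac12\vr u^2)$.

Motivated by computations in two dimensions, Fjordholm, K\"appeli, Mishra and Tadmor \cite{FKMT} argued that the limit of a scheme should be sought among Young measures. Feireisl, Luk\'a\v cov\'a-Medvi\v dov\'a, She and Wang \cite{FLSW} showed that this measure is the pointwise limit, or \emph{$\mathcal K$-limit}, of Ces\`aro averages along a subsequence of meshes. Luk\'a\v cov\'a-Medvi\v dov\'a and Yuan \cite{LY} extended the theory to the Godunov method \cite{God}. These results do not decide the question on which the approach rests: does a standard dissipative scheme, applied to \eqref{euler} with fixed data, ever generate a Young measure other than a Dirac mass? The evidence for non--convergence in \cite{Ell,FKMT,FLSW} is computational.

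For one--dimensional data of small total variation one expects strong convergence. This is known for the Glimm scheme \cite{Gli}, for vanishing viscosity \cite{BB} and for the semidiscrete upwind scheme \cite{Bia}. The Godunov method converges, up to subsequences, for isentropic gases \cite{DCL} and for systems with straight shock curves \cite{LT,BJ}. Following an observation of Serre \cite{Ser}, Bressan, Jenssen and Baiti \cite{BJB} constructed a $2\times2$ system for which it amplifies the total variation by a logarithmic factor. They left open whether the method nevertheless converges, see also \cite{Bre}.

We answer both questions for the Godunov method applied to \eqref{euler}. A short form of Theorem \ref{main} is the following.

\medskip
{\it Let $\gamma\ne5/3$, let $q$ be any sufficiently large integer, and fix the Courant number of the shocks to be $1-1/q$. For all weak symmetric two--shock Riemann problems, with at most countably many exceptional strengths, the Godunov solutions exist globally and satisfy the CFL condition, but no subsequence converges strongly. Their Young measure has at least two atoms at every point between the shocks, and their total variation grows like $t/h$.}
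\medskip

The entropy that a discrete shock leaves in a cell depends on the phase of the time step at which the shock passes. If the gas behind the shock is at rest, the resulting pattern consists of stationary contact discontinuities, which the scheme does not damp. Post--shock errors are familiar in computations, see Noh \cite{Noh} and Arora and Roe \cite{AR}. The closest precursor of our result is the numerical study of Banks \cite{Banks}, who reported a pathology of the Godunov method behind the shocks of impact problems. We know of no earlier proof that such oscillations persist in the limit.

The proof has three parts. First, we construct discrete shock profiles with a periodic \emph{wake}, uniformly in $q$. The theory of Majda and Ralston \cite{MR} does not apply, because one characteristic speed vanishes. Second, we show that the wake is not zero. We do not expand it in the shock strength. Instead we use analytic continuation twice, and reduce the question to an elementary inequality for a strong shock of the semidiscrete Burgers equation. Third, we prove that the profile attracts the solution with Riemann data. Here we use integrated variables and weights in the manner of Goodman \cite{Goo}, see also \cite{LX,MM}, together with an acoustic energy that tolerates oscillations of the density on the grid scale.

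Section \ref{S2} describes the scheme. The three parts of the proof occupy Sections \ref{S3}, \ref{S4} and \ref{S5}. The Young measure and the $\mathcal K$-limit are identified in Section \ref{S6}.

\section{Approximate solutions}\label{S2}

\subsection{Godunov method}

Let $G(U_l,U_r)$ be the value of $F$ on the ray $x=0$ of the exact Riemann solution. For a mesh size $h$ and time step $\la h$, the Godunov method is
\begin{equation}\label{scheme}
U_j^{n+1}=U_j^n-\la\big[G(U^n_j,U^n_{j+1})-G(U^n_{j-1},U^n_j)\big],
\end{equation}
and $U_h=U_j^n$ on $[n\la h,(n+1)\la h)\times[jh,(j+1)h)$.

Let $U_-$ be the state $\vr=1$, $u=0$, $p=1/\gamma$, whose sound speed is $1$. Put $\Gamma=(\gamma+1)/2$. For $\sigma<1$ close to $1$, the state $U_+$ given by
\[
u_+=\frac{\sigma-1/\sigma}{\Gamma},\qquad p_+=\frac1\gamma+\sigma u_+,\qquad \vr_+=\frac{\sigma}{\sigma-u_+}
\]
is the right state of a Lax 3--shock with left state $U_-$ and speed $\sigma$. With $\Rf(\vr,m,E)=(\vr,-m,E)$, we take
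\begin{equation}\label{data}
U(0,x)=U_+\ \text{ for }x>0,\qquad U(0,x)=\Rf U_+\ \text{ for }x<0 .
\end{equation}
The exact solution equals $U_-$ for $|x|<\sigma t$. The array $U_j^n$ does not depend on $h$, and $U^n_{-1-j}=\Rf U^n_j$. Thus we may also think of a gas hitting an impermeable wall at $x=0$.

We use an integer $q$ and a small number $\ka>0$ as parameters:
\begin{equation}\label{par}
\delta=\frac1q,\qquad \alpha=1-\delta,\qquad \frac1\sigma=1+\frac{\ka\delta}2,\qquad \la=\frac\alpha\sigma,\qquad \ep=\frac{\ka\delta\sigma}{\Gamma}.
\end{equation}
The shock has strength $\ep$ and advances $\alpha$ cells per step. Unless stated otherwise, the constants in $\lesssim$ and $O(\cdot)$ depend only on $\gamma$. In pointwise estimates, the quantities on the right--hand side are maximized over the cells involved.

\subsection{Structure of the numerical flux}

We use the characteristic coordinates $V=(w,y,z)$ at $U_-$,
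\[
w+y=(\gamma-1)(E-E_-),\qquad w-y=m,\qquad z=\vr-1-w-y,
\]
and call $a=(w,y)$ the acoustic part. The reflection $\Rf$ exchanges $w$ and $y$. We write $\G=(\G^w,\G^y,\G^z)=(\G^a,\G^z)$ for the components of $G-F(U_-)$ in the same basis.

Near $U_-$, the flux is determined by three binary choices: the 1--wave is a shock or a rarefaction, the same for the 3--wave, and the state is taken on the left or on the right of the contact. Fixing these choices gives eight real analytic functions, defined on a full neighbourhood of $(U_-,U_-)$. We call them \emph{branches}. The Godunov flux is a continuous selection of the branches. Hence bounds on their derivatives yield the corresponding difference estimates for it. Set
\[
c_1=\frac{3\gamma-5}8,\qquad c_2=1-\gamma,\qquad X=(\hat y,\hat z)=(y-c_1w^2,\ z-c_2w^2).
\]

\begin{Lemma}\label{flux}
Every branch vanishes if $a_l=a_r=0$, and
\[
\G^w=w_l+\tfrac\Gamma2w_l^2+N^w,\qquad \G^y=c_1w_l^2-\hat y_r+N^y,\qquad \G^z=c_2w_l^2+N^z .
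\]
As a function of $(w,X)$, the remainder satisfies $|N|\lesssim|w|^3+(|w|+|\hat y|)|X|$ and
\[
|\partial_wN|\lesssim|w|^2+|X|,\qquad|\partial_{\hat y}N|\lesssim|w|+|X|,\qquad|\partial_{\hat z}N|\lesssim|w|+|\hat y| .
\]
Moreover, $w_+=-\ep+O(\ep^2)$ and $X_+=O(\ep^3)$.
\end{Lemma}

\begin{proof}
If $a_l=a_r=0$, both intermediate states have $u=0$ and $p=1/\gamma$, so $\G=0$. The linear part of every branch is $(w_l,-y_r,0)$. On the 3--rarefaction curve through $U_-$, with $\vr=1+r$,
\[
m=r+\tfrac{\gamma+1}4r^2+O(r^3),\qquad(\gamma-1)(E-E_-)=r+(\gamma-1)r^2+O(r^3).
\]
Thus $X=O(w^3)$ on this curve, and $dF=(1+\Gamma w+O(w^2))\,dU$ along it. Shock and rarefaction curves have second order contact. This gives the claim about $U_+$, and shows that $G=F(U_l)+O(|w|^3)$ if $X_l=X_r=0$. Hence $N$ has no linear part, is $O(|w|^3)$ for $X=0$, and vanishes for $w=\hat y=0$. The estimates follow from Taylor's formula.
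\end{proof}

The following decreasing function of the specific entropy is convenient:
\begin{equation}\label{eta}
\eta=\vr\,(\gamma p)^{-1/\gamma}=1+z+(\gamma-1)(w^2+y^2)+O(|a||z|+|a|^3).
\end{equation}

\begin{Lemma}\label{entropy}
Let $U_0'$ be obtained by one step of \eqref{scheme} from states $U_{-1},U_0,U_1$ in a small neighbourhood of $U_-$, depending on $q$. Let $d$ be the largest jump of $(u,p)$ between these states, and $[U]$ the largest jump of $U$. Then
\begin{equation}\label{maxp}
\eta_0'=\eta_0+\beta_-(\eta_{-1}-\eta_0)+\beta_+(\eta_1-\eta_0)-\Pi,\qquad0\le\beta_\pm\lesssim|a|,\quad0\le\Pi\lesssim d^2 .
\end{equation}
For any choice of branches, $\mathcal H=\eta_0'-\eta_0$, as a function of $(a_i,\eta_i)$, satisfies
\begin{equation}\label{dH}
|\partial_a\mathcal H|\lesssim[U],\qquad|\partial_\eta\mathcal H|\lesssim|a|+[U].
\end{equation}
\end{Lemma}

\begin{proof}
First add to $U_0$ only the contributions of the incoming 1-- and 3--waves, of strengths $d_1,d_3$. They do not change $\eta$ to first order. The second order change is a quadratic form depending continuously on $U_0$. At $U_0=U_-$ the new state has $w\approx\la d_3$, $y\approx\la d_1$, $z\approx\la c_2(d_1^2+d_3^2)$. By \eqref{eta}, the form is then $-(\gamma-1)\la(1-\la)(d_1^2+d_3^2)$, which is negative definite.

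A contact entering from the right with speed $u^*<0$ adds $\la|u^*|(\vr_r^*-\vr_l^*)(1,u^*,\frac12u^{*2})$. This changes $\eta$ by $\beta_+(\eta_r^*-\eta_l^*)$, with $\beta_+$ comparable to $|u^*|$. Here $-Cd^3\le\eta_r^*-\eta_1\le0$ and $\eta_l^*-\eta_0=O(|d_1|^3)$. The left contact is treated in the same way, and \eqref{maxp} follows.

Since $\nabla\eta$ is a left eigenvector of $F'$ with eigenvalue $u$, the differential of $\mathcal H$ at a constant triple is $-\la u\,(d\eta_i-d\eta_k)$, where $i,k$ are the cells selected by the branches. This gives \eqref{dH}.
\end{proof}

\section{Discrete shock profiles}\label{S3}

We look for solutions $V_j^n=\Phi(j-\alpha n)$, where $\Phi=(w,y,z)$ is defined on the lattice $\delta\Z$.

\begin{Definition}[Patterns]
A \emph{pattern} assigns a branch $\G_\xi$ to every $\xi\in\delta\Z$. We write $\G(\xi)=\G_\xi(\Phi(\xi),\Phi(\xi+1))$, where $\G_\xi$ is either given by a pattern or is the Godunov flux for all $\xi$.
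\end{Definition}

The profile equation is
\begin{equation}\label{prof}
\Phi(\xi-\alpha)=\Phi(\xi)-\la[\G(\xi)-\G(\xi-1)],\qquad\Phi(+\infty)=V_+ .
\end{equation}
A subscript $+$ denotes the value at $+\infty$. Put
\[
Tf(\xi)=f(\xi+\delta),\quad\nabla=\frac{T-1}\delta,\quad M=\delta\sum_{l=0}^{q-1}T^l,\quad\langle f\rangle=\sum_{j\in\Z}\big(f(j)-f_+1_{j\ge0}\big).
\]
We have $M\nabla=T^q-1$, and the Rankine--Hugoniot condition reads $\la\G_+=\alpha V_+$. Hence, given $\Phi(+\infty)=V_+$, equation \eqref{prof} is equivalent to each of
\begin{equation}\label{int}
\delta\nabla\Phi=(T^q-1)(\Phi-\la\G),\qquad\qquad\delta\Phi=M(\Phi-\la\G).
\end{equation}

We need an estimate of two renewal kernels that is uniform in $q$. The proof uses the coupling method, cf. \cite{Lin}.

\begin{Lemma}\label{renew}
Let $P(T)$ be either $M$ or $(1-\la)T^{q-1}+\la T^{2q-1}$, where $q\ge4$ and $\ka\le1$. Write $(1-P)^{-1}=\sum_{l\ge0}k_lT^l$ and $k_\infty=1/P'(1)$. There is an absolute constant $c_0\in(0,\frac14]$ such that
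\[
\sum_{iq\le l<(i+1)q}|k_l-k_\infty|\lesssim e^{-2c_0i}\quad\text{in the first case},\qquad\lesssim e^{-2c_0\delta^3i}\quad\text{in the second}.
\]
\end{Lemma}

\begin{proof}
Consider the random walk whose step has generating function $P$. The expected number of visits to $l$ of the walk started at $r$ is $k_{l-r}$. The identity $\sum_r\mathbb P(\text{step}>r)k_{l-r}=1$ shows that $k_\infty$ is a fixed convex combination of the $k_{l-r}$, $0\le r\le2q$. The expected number of visits to a window of length $q$ is bounded, whatever the starting point. It is therefore enough to make two walks, at most one maximal step apart, land on a common site with probability at least $c>0$ while advancing at most $Cq$, respectively $Cq^4$, sites. After a failure, the lagging walk catches up and the attempt is repeated.

In the first case two steps suffice, since the two triangular distributions overlap. In the second, the displacement after $n$ steps is $n(2q-1)-qB_n$, where $B_n$ is binomial with parameter $1-\la\in[\delta/2,\delta]$. The walk from $0$ after $n$ steps meets the walk from $r$ after $n+r$ steps if $B'_{n+r}=B_n+2r$. By unimodality, the total variation distance between these two laws is at most $2r\max_k\mathbb P(B_n=k)\lesssim q(n\delta)^{-1/2}$. This is less than $\frac12$ for $n=Cq^3$.
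\end{proof}

Let $\vp_0(\xi)=(1+e^{-\ka\xi})^{-1}$ and $\mu=c_0\min(\ka,\delta^3)$. Define the weights
\[
\fe_0=e^{-\ka|\xi|/2},\qquad\fe_1=\min(e^{\mu\xi},e^{-\ka\xi/2}),\qquad\fe_2=\min(1,e^{-\ka\xi/2}),\qquad\fd=\ka\fe_0+\mu\fe_1 .
\]
The first three describe the shock layer, the sound it emits, and the wake. Sums of $\fd$ with step $1$ or $\alpha$ are bounded.

\begin{Proposition}\label{exist}
There are $q_0$ and $\ka_0$ such that the following holds for $q\ge q_0$ and $0<\ka<\ka_0$. For the Godunov flux and for every pattern, \eqref{prof} has a solution with $\langle w+y\rangle=0$. Writing $w=-\ep\vp$ and $\vp=\vp_+\vp_0+\psi$, we have
\begin{equation}\label{bounds}
\begin{gathered}
|\psi|+\ka^{-1}|\nabla\psi|\lesssim\fd,\qquad|N-N_+\vp_0|\lesssim\ep^2\delta\,\fd,\\
|\hat y-\hat y_+\vp_0|\lesssim\ep^2\delta\,\fe_1,\qquad|\hat z-\hat z_+\vp_0|\lesssim\ep^2\delta\,\fe_2 .
\end{gathered}
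\end{equation}
Moreover:
\begin{itemize}
\item As $\xi\to-\infty$, $z$ converges exponentially to an $\alpha$--periodic function $D$ of mean zero, the \emph{wake}.
\item For a fixed pattern, $D$ is real analytic in $\ka\in(0,\ka_0)$.
\item If the Godunov flux agrees with a pattern along its profile, then the two profiles coincide.
\end{itemize}
\end{Proposition}

\begin{proof}
\emph{Step 1: a fixed point problem.} By Lemma \ref{flux} and \eqref{par}, the first component of \eqref{int} is
\begin{equation}\label{phi}
\vp=M(\vp-f),\qquad f=\frac{\alpha\ka}2\vp(1-\vp)-\frac{\la N^w}{\delta\ep},\qquad f_+=0 .
\end{equation}
It follows from $\nabla\vp=\frac2\alpha Jf$, where $J=\frac\alpha2(1-T^q)(1-M)^{-1}$. By Lemma \ref{renew}, the kernel of $J$ has total mass $1$ and decays exponentially in $\xi$, uniformly in $q$. We write this equation as
\begin{equation}\label{psi}
\nabla\psi-\ka(1-2\vp_0)\psi=H:=\tfrac2\alpha Jf-\vp_+\nabla\vp_0-\ka(1-2\vp_0)\psi .
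\end{equation}
The other components of \eqref{prof} are
\[
\hat y(\xi-\alpha)=(1-\la)\hat y(\xi)+\la\hat y(\xi+1)+\Xi_1(\xi),\qquad\hat z(\xi-\alpha)=\hat z(\xi)+\Xi_2(\xi),
\]
where $\Xi_1=c_1\Theta-\la(1-T^{-q})N^y$, $\Xi_2=c_2\Theta-\la(1-T^{-q})N^z$, and
\[
\Theta(\xi)=w^2(\xi-1)-w^2(\xi-1+\delta)+(1-\la)\big[w^2(\xi)-w^2(\xi-1)\big].
\]
With the second kernel of Lemma \ref{renew}, for which $k_\infty=\delta/(\alpha+\la)$, we solve them by
\begin{equation}\label{X}
\begin{split}
\hat z(\xi)&=\hat z_++\sum_{n\ge1}\Xi_2(\xi+n\alpha),\\
\hat y(\xi)&=\hat y_++\sum_{l\ge0}k_l\,\Xi_1(\xi+\alpha+l\delta)=\frac{I(\xi-\delta)}{\alpha+\la}+\sum_{l\ge0}(k_l-k_\infty)\,\Xi_1(\xi+\alpha+l\delta).
\end{split}
\end{equation}
Here $I=c_1\delta w^2-c_1(1-\la)Mw^2+\la MN^y$. The last equality holds because the sum of $\Xi_1$ telescopes and $(\alpha+\la)\hat y_+=I_+$ by the Rankine--Hugoniot condition.

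We also rewrite the normalization. For a solution, the first equation in \eqref{int} gives $\langle T^ly\rangle=\langle y\rangle+l\delta y_+$. The second then gives
\[
\langle y\rangle=\mathcal Y:=\frac{\la\big\langle M[c_1(1+T^q)w^2+N^y]\big\rangle-\big(\la+\frac\alpha2(1+\la)\big)y_+}{\alpha+\la}.
\]
As $\langle\vp_0\rangle=-\frac12$, the condition $\langle w+y\rangle=0$ becomes
\begin{equation}\label{norm}
\ka\langle\psi\rangle=H_0:=\tfrac12\ka\vp_++\ka\mathcal Y/\ep .
\end{equation}
Evaluating the right--hand sides of \eqref{psi}--\eqref{norm} at a given $(\psi,X)$, we obtain a map $(\psi,X)\mapsto(\psi^\sharp,X^\sharp)$.

\emph{Step 2: estimates.} We use the norms
\[
\|\psi\|=\sup\frac{\ka|\psi|+|\nabla\psi|}{\fd},\qquad\|X\|=\frac1{\ep^2\delta}\sup\Big(\frac{|\hat y-\hat y_+\vp_0|}{\fe_1}+\frac{|\hat z-\hat z_+\vp_0|}{\fe_2}\Big)
\]
on the set $\|\psi\|\le\sqrt\ka$, $\|X\|\le A$, where $A\ge1$, $A\delta\le1$ and $A^2\ka\le1$. A dot denotes the difference between two arguments. Recall that $\ep\approx\ka\delta$. For $\xi\le0$ we have $|w|\lesssim\delta\fd$ and $\ep^2\delta\fe_1\lesssim\ka\fd$. For $\xi\ge0$ we have $\fe_i\approx\fd/\ka$. Lemma \ref{flux} therefore yields
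\[
|N-N_+\vp_0|+|\Xi_i|\lesssim\ep^2\delta\,\fd,\qquad|\dot N|+|\dot\Xi_i|\lesssim\ep^2\delta\,\fd\,\big(\|\dot\psi\|+(\delta+A\ka)\|\dot X\|\big).
\]
Also $\sum_{n\ge1}\fd(\xi+n\alpha)\lesssim\fe_2(\xi)$ and $\sum_{i\ge0}e^{-2\mu i}\fd(\xi+i)\lesssim\fe_1(\xi)$. Hence \eqref{X} and Lemma \ref{renew} give
\[
\|X^\sharp\|\le C,\qquad\|\dot X^\sharp\|\lesssim\|\dot\psi\|+(\delta+A\ka)\|\dot X\|,
\]
with $C\ge1$ independent of $A$. We fix $A=4C$.

Next put $n=2\la N^w/(\alpha\delta\ep)$, so that $n_+=\ka\vp_+(1-\vp_+)$. Then
\[
\begin{split}
H={}&(J-1)\big[\ka\vp(1-\vp)-n_+\vp_0\big]-J[n-n_+\vp_0]\\
&+\big[\ka\vp_+^2\vp_0(1-\vp_0)-\vp_+\nabla\vp_0\big]+2\ka(1-\vp_+)\vp_0\psi-\ka\psi^2 .
\end{split}
\]
Since $J$ has mass $1$, the first term is estimated by the gradient of the bracket, which is $O(\ka\fd)$. The remaining terms are $O(\ka\fd)$ as well, and $\mathcal Y=O(\ep^2/\ka)$. Thus $\sup|H|/\fd+|H_0|\lesssim\ka$, and the same computation gives the Lipschitz constant $O(\sqrt\ka)$.

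The homogeneous equation \eqref{psi} has a positive solution comparable to $e^{-\ka|\xi|(1+O(\ka))}$, whereas $\fd$ decays at a rate at most $\ka/2$. Variation of constants, starting from $\xi=0$, shows that \eqref{psi}, \eqref{norm} have a unique solution, of norm $\lesssim\sup|H|/\fd+|H_0|$. Consequently,
\[
\|\psi^\sharp\|\lesssim\ka,\qquad\|\dot\psi^\sharp\|\lesssim\sqrt\ka\,(\|\dot\psi\|+\|\dot X\|).
\]
For small $\delta$ and $\ka$, the map is a contraction in the norm $\|\psi\|+\ka^{1/4}\|X\|$. Its fixed point satisfies \eqref{bounds}.

\emph{Step 3: the wake.} By \eqref{X}, $D(\xi)=\hat z_++\sum_{n\in\Z}\Xi_2(\xi+n\alpha)$. Letting $\xi\to-\infty$ in \eqref{int} gives $\sum_{l=1}^{q-1}D(l\delta)=0$. The last assertion of the proposition follows from the uniqueness of the fixed point.

The estimates remain valid if $\ka$ is replaced in the weights by any $\ka_*\in[\ka/2,\ka]$. The fixed point does not change, since its norms at most double. We may therefore freeze the weights locally in $\ka$. For a pattern, the map is then analytic in $(\ka,\psi,X)$. Indeed, only eight analytic functions occur, and $\sum(k_l-k_\infty)T^l$ is a rational function of $T$ and $\la$ with no poles in $|T|<e^{2c_0\delta^4}$. The analytic implicit function theorem completes the proof.
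\end{proof}

\section{Oscillations behind the shock}\label{S4}

\subsection{A scalar problem}

Letting $q\to\infty$ in \eqref{phi} leads, with $K=\ka/2$, to
\begin{equation}\label{scalar}
\vp(\xi)=\int_\xi^{\xi+1}\big[\vp-K\vp(1-\vp)\big].
\end{equation}
Only small $K$ arise from the Euler system, but we study \eqref{scalar} for all $K>0$.

\begin{Lemma}\label{burgers}
For all $K>0$ outside a discrete subset of $(0,\infty)$, no solution of \eqref{scalar} that converges exponentially to $0$ at $-\infty$ and to $1$ at $+\infty$ satisfies
\begin{equation}\label{flat}
\sum_{n\in\Z}\big[\vp^2(x+n)-\vp^2(n)\big]=x\qquad\text{for all }x\in[0,1].
\end{equation}
\end{Lemma}

\begin{proof}
Put $\sa=1+K$, $\sbb=1-K$ and $\su(t)=\sbb+2K\vp(-t)$. Then
\begin{equation}\label{dde}
\su(t)-\sa=\frac12\int_{t-1}^t(\su^2-\sa^2),\qquad\su'(t)=\frac{\su(t)^2-\su(t-1)^2}2 .
\end{equation}
The constant solutions of the first equation are $\sa$ and $\sbb$. The characteristic equation at such a constant $e$ is $e(1-\exp(-s))/s=1$. It has no imaginary roots $s\ne0$.

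For $e<1$ it has no roots with $\operatorname{Re}s\ge0$. This is clear if $0\le e<1$. If $e<0$, such a root would satisfy $|s-e|\le|e|$, hence $s=0$, which is not a root. As $e$ passes through $1$, one simple root crosses the origin. Thus for $e=\sa$ there is exactly one root $s>0$ in the closed right half--plane.

By the standard theory of Volterra equations \cite{GLS}, a solution converging exponentially to $\sa$ as $t\to-\infty$ has the form $\sa-A\exp(st)+o(\exp(st))$ and is determined by $A$. If $A\le0$, then $\su\ge\sa$ for all $t$. Up to translation we may therefore take $A=1$. For every $K>0$ this solution exists for $t\ll0$, as a convergent power series in $\exp(st)$, and it depends analytically on $K$.

It continues globally with $|\su|<\sa$. Indeed, the first equation in \eqref{dde} excludes reaching $\sa$, and the second excludes reaching $-\sa$. Moreover,
\[
\frac{d}{dt}\Big(\frac{\su^3}3-\frac14\int_{t-1}^t\su^4\Big)=(\su')^2 .
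\]
Hence $\su'\to0$, and $\su$ converges to a constant solution other than $\sa$, that is, to $\sbb$. Since $\sbb$ is linearly stable, the convergence is exponential, uniformly for complex $K$ near any given positive value. Thus
\[
\Omega_K(t)=\sum_{n\in\Z}(\su\su')(t+n)
\]
is analytic in $K\in(0,\infty)$ for each $t$. Equation \eqref{scalar} gives $\sum_n\vp'(x+n)=1$, so \eqref{flat} implies $\Omega_K\equiv-2K$. It remains to exclude this identity for a single value of $K$.

Take $K=4$, so $\sbb=-3$, and let $t_0$ be the first zero of $\su$. From $\su'=\int_{t-1}^t\su\su'$ we get $\su'<0$ for $t\le t_0$. From $\su'\le\su^2/2$ we get $\su\le0$ for $t\ge t_0$. Write $\su_n=\su(t_0+n)$. The terms of $\Omega_4(t_0)$ with $n\le0$ are non--positive. For $n\ge1$,
\[
\su_n\su_n'=\frac{\su_n^3-\su_{n-1}^3}3+\frac{(\su_n-\su_{n-1})^2(\su_n+2\su_{n-1})}6\le\frac{\su_n^3-\su_{n-1}^3}3 .
\]
Therefore $\Omega_4(t_0)\le\sbb^3/3=-9<-8=-2K$.
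\end{proof}

\subsection{Fixed patterns}

\begin{Lemma}\label{pattern}
If $q_0$ is large enough, then for every $q\ge q_0$ and every pattern, the set of $\ka\in(0,\ka_0)$ with $D\equiv0$ is countable.
\end{Lemma}

\begin{proof}
Fix $\ka<\ka_0$ such that Lemma \ref{burgers} applies to $K=\ka/2$. By analyticity, it suffices to show that $D\not\equiv0$ at this $\ka$, for all large $q$ and all patterns. Suppose that $D\equiv0$ along a sequence of patterns with $q\to\infty$.

Sum the third component of \eqref{prof} over $\xi+\alpha\Z$. Using $1=\alpha+\delta$ and $\la\G^z_+=\alpha z_+$, we get
\[
D(\xi)=\delta z_+-\la\sum_{n\in\Z}\big[\G^z(\xi+n\alpha)-\G^z(\xi-\delta+n\alpha)\big].
\]
A second summation, over $0<\xi\le x$ with $x\in\delta\Z\cap[0,1]$, gives
\[
\la\sum_n\big[\G^z(x+n\alpha)-\G^z(n\alpha)\big]=xz_+ .
\]
Insert $\G^z=c_2\ep^2\vp^2+N^z$ and $z_+=c_2\ep^2+O(\ep^3)$. By \eqref{bounds},
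\[
\sum_n\big[\vp^2(x+n\alpha)-\vp^2(n\alpha)\big]=x+O(\delta).
\]
Again by \eqref{bounds}, the interpolants of $\vp$ are uniformly Lipschitz. A subsequence converges locally uniformly to a solution of \eqref{scalar} with $|\vp-\vp_0|\lesssim\ka\fe_0$. The terms with $|n|>L$ contribute $O(\ka^{-1}e^{-\ka L/4}+\mu)$ to the last sum, and $\mu\to0$. Hence the limit satisfies \eqref{flat}, a contradiction.
\end{proof}

\subsection{The Godunov flux}

There are uncountably many patterns. We show that a Godunov profile without a wake can use only countably many of them.

\begin{Proposition}\label{wake}
Let $\gamma\ne5/3$ and $q\ge q_0$. There is $\ka_q>0$ such that the Godunov profile has $D\not\equiv0$ for all but countably many $\ka\in(0,\ka_q)$.
\end{Proposition}

\begin{proof}
Suppose that $D\equiv0$. We prove that the branch selected along $\Phi$ is eventually constant as $\xi\to-\infty$, and also as $\xi\to+\infty$. Such patterns form a countable set, so the result then follows from Proposition \ref{exist} and Lemma \ref{pattern}.

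Fix one end, with limit $\overline U=U_\mp$. The profile converges to it exponentially. Let $\la_i,r_i$ be the eigenvalues and eigenvectors of $F'(\overline U)$, and $\nu_i=\la|\la_i|$. The linearization of \eqref{prof} at $\overline U$ is diagonal. On $e^{s\xi}r_i$ it acts by the factor
\[
\chi_3(s)=e^{-\alpha s}-1+\nu_3(1-e^{-s}),\qquad\chi_i(s)=e^{-\alpha s}-1-\nu_i(e^s-1),\quad i=1,2,
\]
where $s$ is taken modulo $2\pi\mathrm iq$. The decaying exponents have $\operatorname{Re}s>0$ at $U_-$ and $\operatorname{Re}s<0$ at $U_+$. None of them is a zero of $\chi_2$: at $U_-$ we have $\nu_2=0$, and at $U_+$ we have $|e^{-\alpha s}|>1\ge|1-\nu_2+\nu_2e^s|$.

For $\ka=0$, the only imaginary zero of $\chi_1$ or $\chi_3$ is $s=0$. It is simple for $\chi_1$ and double for $\chi_3$. Hence there is $s_0(q)>0$ such that, for small $\ka$, these two functions have just one further zero in $|\operatorname{Re}s|\le s_0$. It is a real simple zero $s=O(\ka)$ of $\chi_3$. It has the sign of $\nu_3-\alpha$, so it is decaying by the Lax inequalities.

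A difference operator whose symbol has no zero on the line $\operatorname{Re}s=b$ is invertible on $e^{b\xi}\ell^\infty$. So a function whose image is $O(e^{b\xi})$ near the chosen end is a homogeneous solution there, up to $O(e^{b\xi})$. The nonlinearity is quadratic, and iteration gives
\[
\Phi(\xi)=\overline U+Ae^{s\xi}r_3+O(e^{2s\xi}).
\]
Here we identify states with their coordinates, and the constants in $O(\cdot)$ may depend on the profile.

If $A=0$, the iteration continues and gives $\Phi-\overline U\in e^{\pm s_0\xi}\ell^\infty$ on the whole lattice. The inverse of the linearization on this space is bounded uniformly in $\ka$, while the nonlinear remainder is at most $C\ka|\Phi-\overline U|$ everywhere. This forces $\Phi\equiv\overline U$, which is false. Thus $A\ne0$, and the strength of the 3--wave has a constant sign near the chosen end. So does the speed of the contact: it tends to $u_+<0$ at $+\infty$, and it is asymptotic to a non--zero multiple of $e^{s\xi}$ at $-\infty$.

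It remains to consider the 1--wave. Write the 3--rarefaction curve through $\overline U$ as
\[
\mathcal C(t)=\overline U+tr_3+t^2(\bar c_1r_1+\bar c_2r_2)+O(t^3).
\]
With the natural normalization, $\bar c_1=c_1+O(\ep)\ne0$, because $\gamma\ne5/3$. Write $\Phi=\mathcal C(t)+\check yr_1+\check zr_2$, where $t=Ae^{s\xi}+O(e^{2s\xi})$ and $\check y,\check z=O(e^{2s\xi})$. As in Lemma \ref{flux}, the $r_1$--component of $G-F(\overline U)$ is $\la_3\bar c_1t_l^2+\la_1\check y_r+O(e^{3s\xi})$. The $r_1$--component of \eqref{prof} then gives
\[
\check y(\xi)=-\bar c_1A^2\,\frac{\chi_3(2s)}{\chi_1(2s)}\,e^{2s\xi}+O(e^{3s\xi}),
\]
with a non--zero leading coefficient. The 1--wave has strength $\check y(\xi+1)-\check y(\xi)+O(e^{3s\xi})$, so its sign is eventually constant too.
\end{proof}

\section{Stability}\label{S5}

From now on $\Phi=(a_\Phi,z_\Phi)$ is the Godunov profile, evaluated at $\xi=j-\alpha n$, and $V=(a,z)$ is the solution of \eqref{scheme}, \eqref{data}. Constants may now depend on $q$, but not on $\ka$. A prime denotes the next time level, and $\Delta f_j=f_{j+1}-f_j$.

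\begin{Proposition}\label{stab}
If $q_0$ is large enough, $q\ge q_0$, and $\ka$ is small depending on $q$, then the scheme is defined for all $n$, $\sup|V_j^n|\lesssim\ka^{7/10}$, and
\begin{equation}\label{l2}
\sum_{n\ge0}\sum_{j\ge0}\big|\G(V^n_{j-1},V^n_j)-\G(\Phi(\xi-1),\Phi(\xi))\big|^2<\infty .
\end{equation}
\end{Proposition}

We assume $\ka\le\delta^3$, so that $\mu=c_0\ka$. Then \eqref{bounds} gives
\begin{equation}\label{PhiB}
|a_\Phi-a_+\vp_0|\lesssim\ka^2e^{-\mu|\xi|},\qquad|z_\Phi-z_+\vp_0|\lesssim\ka^2\min(1,e^{-\mu\xi}).
\end{equation}
Put $\nu=\alpha\delta/2$, so that $\la=\alpha+\nu\ka$ and $\la\Gamma\ep=2\nu\ka$. With $\theta=c_0/2$, set
\[
\sx=\ka\xi,\quad\tau=\ka+\nu\ka^2n,\quad\omega=e^{\theta\sx},\quad\ob=\frac\omega{1+\omega},\quad\fh=e^{-\tau/4-\theta|\sx|}.
\]

\subsection{A comparison solution}

The Riemann data are not a small perturbation of $\Phi$. We describe the transition by the viscous Burgers equation. Let $k(\tau,\sx)$ solve $k_\tau=k_{\sx\sx}$ with $k(0,\sx)=e^{-|\sx|/2}$, and let
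\[
g=\log\Big(1-\frac{e^{-\tau/4}k}{2\cosh(\sx/2)}\Big),\qquad\Psi=\log(1+e^{\sx})+g .
\]
The function $e^\Psi$ solves $f_\tau=f_{\sx\sx}-f_\sx$ with the log--convex datum $\max(1,e^\sx)$. Hence $\Psi_\sx=\vp_0+g_\sx$ increases from $0$ to $1$, and
\begin{equation}\label{g}
g_\tau+g_\sx=g_{\sx\sx}+2\vp_0g_\sx+g_\sx^2,\qquad|g|+|\partial^i_\sx g|\lesssim(1+\tau^{-(i-1)/2})\,e^{-\tau/4-|\sx|/2},\quad1\le i\le4 .
\end{equation}
For $j\in\Z$ put $B_j=-(\ep/\ka)g(\tau,\sx)$ and
\[
a_j^\flat=a_\Phi+(\Delta B_j,0),\qquad\mathcal F_j=\G^a(\Phi(\xi-1),\Phi(\xi))-\la^{-1}(B'_j-B_j,0).
\]
We add the mirror image. For $j\ge0$ let
\[
\tilde a_j=a_j^\flat+\Rf a^\flat_{-1-j},\qquad\tilde z_j=z_\Phi,\qquad\widetilde{\mathcal F}_j=\mathcal F_j-\Rf\mathcal F_{-j},
\]
and extend $\widetilde V=(\tilde a,\tilde z)$ by $\widetilde V_{-1-j}=\Rf\widetilde V_j$. Then $\tilde a'=\tilde a-\la\Delta\widetilde{\mathcal F}$ exactly. For $j\ge-1$ we have
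\begin{equation}\label{tilde}
|\tilde a|\lesssim\ka\ob,\qquad|\tilde a-a_\Phi|\lesssim\ka\fh,\qquad|\Delta\tilde a|\lesssim\ka^{3/2}e^{-\mu|\xi|}.
\end{equation}
Define the errors and their primitives by
\[
v=(v^w,v^y)=a-\tilde a,\qquad\sz=z-\tilde z,\qquad\mathbf W_j=(W_j,Y_j)=-\sum_{i\ge j}v_i\quad(j\ge0).
\]
They decay at least like $e^{-\mu j}$, since $V_j^n=V_+$ for $j>n$.

\begin{Lemma}\label{resid}
For $j\ge0$, the residual $r_j=\G^a(\widetilde V_{j-1},\widetilde V_j)-\widetilde{\mathcal F}_j$ has the form $(0,r_1)+r_2$, where $r_1$ is defined for all $j\in\Z$ and
\[
|r_1|\lesssim\ka^2\fh,\qquad|\Delta r_1|\lesssim\ka^3(1+\tau^{-1/2})\fh,\qquad|r_2|\lesssim\ka^3(1+\tau^{-1})\fh .
\]
At $n=0$ we have $\sum_j(1+\omega)|\mathbf W_j|^2\lesssim1$ and $\sum_j|v_j|^2\lesssim\ka^{3/2}$. At all times, $W_0+Y_0=0$.
\end{Lemma}

\begin{proof}
First omit the mirror image. Adding $b=\Delta B$ to $w_\Phi$ changes $N$ by $O(\ka^2|b|)$. Up to this error, the second component of the residual is
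\[
r_1=c_1\big[(w^{\flat2}-w_\Phi^2)_{j-1}+(w^{\flat2}-w_\Phi^2)_j\big],
\]
which satisfies the stated bounds. The first component, multiplied by $\la$, is
\[
B_j'-B_j+\la\big(b+\Gamma w_\Phi b+\tfrac\Gamma2b^2\big)_{j-1}=-\ep\nu\ka\big(g_\tau+g_\sx-g_{\sx\sx}-2\vp_0g_\sx-g_\sx^2\big)+O\big(\ka^3(1+\tau^{-1})\fh\big)
\]
by Taylor's formula. The leading term vanishes by \eqref{g}.

The mirror image adds $(y^\flat_{-j},-w^\flat_{-j-1})$ to both terms of $r_j$, up to $O(\ka^2e^{-\mu(j+\alpha n)})$. This error obeys the bound for $r_2$, because $j+\alpha n\ge\frac12(|\xi|+\alpha n)$ and $\tau=\ka(1+\nu\ka n)$.

At $n=0$, the choice of $g(0,\cdot)$ gives
\[
a^\flat_j-a_+1_{j\ge0}=-(\ep/\ka)\big(\Delta[\hat g(\ka j)],0\big)+O(\ka^2e^{-\mu|j|}),\qquad\hat g=g(\ka,\cdot)-g(0,\cdot).
\]
Since $k_\sx(0,\cdot)$ has bounded variation, $|\hat g|\lesssim\sqrt\ka\,e^{-|\sx|/2}$ and $\|\hat g_\sx\|^2_{L^2}\lesssim\sqrt\ka$. The two initial bounds follow. Finally, $W_0+Y_0=\langle w_\Phi+y_\Phi\rangle=0$ at $n=0$. This quantity is conserved, since both energy fluxes vanish at $j=0$.
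\end{proof}

\subsection{Proof of Proposition \ref{stab}}

For a given $n_*$, let sums and suprema run over $0\le n\le n_*$, and put
\[
\begin{gathered}
\sA^2=\sup_n\sum_{j\ge0}(1+\omega)|\mathbf W|^2+\sum_{n,\,j\ge0}(1+\omega)|v|^2,\\
\sB^2=\sup_n\sum_{j\in\Z}|v|^2+\sum_{n,\,j\in\Z}|\Delta v|^2,\qquad\sC^2=\sum_{n,\,j\ge0}\omega\,\sz^2 .
\end{gathered}
\]
We prove by induction on $n_*$ that
\begin{equation}\label{boot}
\sA\le\ka^{-1/4},\qquad\sB\le\ka^{7/10},\qquad\sup|z|\le\ka^{4/3},\qquad\sC\le\ka^{-1/5}.
\end{equation}
This holds for $n_*=0$ by Lemma \ref{resid} and \eqref{PhiB}. Assume it for $n_*$. Then $|V|\lesssim\ka^{7/10}$ and $\sup|\mathbf W|^2\lesssim\sA\sB\le\ka^{9/20}$. We derive strictly better bounds up to time $n_*+1$.

\medskip
\emph{Step 1: the bound on $\sA$.} Let $\Lambda(z)$ be the derivative of $\G^a$ with respect to $(a_l,a_r)$ at $a=0$. It is the same for all branches. Put $\bar w_j=-\ep\Psi_\sx(\tau,\sx)$, which is negative and decreasing in $j$. Lemma \ref{flux} and \eqref{tilde} give
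\[
\mathbf W'_j=\mathbf W_j-\la\big[\Lambda(z)(v_{j-1},v_j)+\mathbf F_j\big],\qquad\mathbf F_j=(F_j^w,F_j^y)=(\Gamma\bar w_jv^w_{j-1},0)+f_j+r_j,
\]
where
\begin{equation}\label{f}
\begin{split}
|f^y|&\lesssim|v|^2+\ka\ob\,(|v|+|\sz|),\\
|f^w|&\lesssim|v|^2+\ka\ob\,\big(|v^y|+|\sz|+\sqrt\ka\,|v|\big)+\ka e^{-\mu\alpha n}|v| .
\end{split}
\end{equation}
The last term comes from the mirror image.

The coefficients of $\Lambda(z)$ oscillate throughout the wake, so we treat them exactly. Put $P=W-Y$, $Q=W+Y$, $Z_j=\sqrt{1+z_j}$, and
\[
R_j=P_{j+1}+Z_jQ_{j+1},\quad\widetilde R_j=P_j+Z_jQ_j,\quad L_j=P_j-Z_jQ_j,\quad\widetilde L_j=P_{j+1}-Z_jQ_{j+1}.
\]
At $a=0$, the linearized pressure and velocity in cell $j$ are $\Delta Q_j$ and $\Delta P_j/Z_j^2$. The linearized fluxes of $P$ and $Q$ are the intermediate pressure $p^*$ and velocity $u^*$, which satisfy
\[
p^*+Z_lu^*=p_l+Z_lu_l,\qquad p^*-Z_ru^*=p_r-Z_ru_r .
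\]
Hence, if $\mathbf F=0$ and $Z$ is frozen,
\[
R_j'=R_j+\frac\la{Z_j}(\widetilde R_j-R_j),\qquad L_j'=L_j+\frac\la{Z_j}(\widetilde L_j-L_j).
\]
Let $\E_0=\frac14\sum_{j\ge0}(R_j^2+L_j^2)$. We use the identity
\begin{equation}\label{conv}
\big((1-\beta)x_1+\beta x_2\big)^2=(1-\beta)x_1^2+\beta x_2^2-\beta(1-\beta)(x_1-x_2)^2 .
\end{equation}
Its last term dissipates $c\sum|v|^2$. The remaining terms telescope for arbitrary $Z_j$:
\[
\sum_{j\ge0}\frac\la{4Z_j}\big(\widetilde R_j^2-R_j^2+\widetilde L_j^2-L_j^2\big)=-\la\sum_{j\ge0}\Delta(PQ)_j=\la P_0Q_0=0 .
\]
The forcing adds
\[
-2\la\sum_{j\ge0}\big(W_{j+1}F^w_{j+1}+Y_jF_j^y\big)+O\Big(\sum|\mathbf F|\,\big(|v|+|\mathbf F|+\ka^{4/3}|\mathbf W|\big)\Big).
\]
Next we update $Z$. The part of $4\E_0$ that depends on it is $\sum z_j(Q_j^2+Q_{j+1}^2)+2\sum Z_j\Delta(PQ)_j$. We have $z'-z=-\la\Delta\G^z$, with $\G_0^z=0$ and $|\G^z|\lesssim\ka^2\ob+\sqrt\ka|v|$. After a summation by parts in the first sum, the change is
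\[
O\Big(\sum\big(\ka^2\ob+\sqrt\ka|v|\big)\big(|\mathbf W|+|v|+|\mathbf F|\big)\big(|v|+|\mathbf F|\big)\Big).
\]

The convective part of $F^w$ has a good sign:
\[
-2\sum_{j\ge0}\bar w_{j+1}W_{j+1}\Delta W_j=-\sum_{j\ge0}\mathfrak m_jW_j^2+O\Big(\ka\sum|v|^2\Big),
\]
where $\mathfrak m_0=-\bar w_1\ge0$ and $\mathfrak m_j=\bar w_j-\bar w_{j+1}\ge0$. By \eqref{g}, there is a constant $\sx_0$ such that $\Psi_\sx\ge\frac34$ for $\sx\ge\sx_0-1$ and $\Psi_\sx\le\frac14$ for $\sx\le1-\sx_0$. Thus $\mathfrak m$ has mass at least $\ep/2$ in $|\sx|\le\sx_0$. Average the inequality $W_j^2\le2W_i^2+2|j-i|\sum|v|^2$ in $i$ against this mass, and sum in $j$. We obtain
\begin{equation}\label{hardy}
\ka^2\sum_{\sx\le\sx_0}\omega W^2\lesssim\sum\mathfrak mW^2+\sum|v|^2 .
\end{equation}

We add the weighted energies $\E_w=\sum_{j\ge1}\omega W^2$ and $\E_y=\sum_{j\ge0}\omega Y^2$. In these we replace $\Lambda(z)$ by $\Lambda(0)$, at the cost of a forcing $O(\ka^{4/3}|v|)$. The principal parts are then
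\[
W_j'=(1-\beta_j)W_j+\beta_jW_{j-1},\qquad Y_j'=(1-\la)Y_j+\la Y_{j+1},
\]
with $\beta_j=\la(1+\Gamma\bar w_j)=\alpha+\nu\ka(1-2\Psi_\sx)$. Apply \eqref{conv}, and recall that $\omega'=e^{-\theta\ka\alpha}\omega$. The principal part lowers $\E_y$ by at least
\[
c\sum\omega\big(|v^y|^2+\ka Y^2\big)+c\,\omega_0Y_0^2 .
\]
In $\E_w$ it dissipates $c\sum\omega|v^w|^2$, creates a boundary term $O(\omega_0W_0^2)=O(\omega_0Y_0^2)$, and multiplies $\omega_jW_j^2$ by
\[
e^{-\theta\ka\alpha}\big(1-\beta_j+\beta_{j+1}e^{\theta\ka}\big)\le1+\theta\nu\ka^2(1-2\Psi_\sx+\theta)+O(\ka^3).
\]
This factor is at most $1-c\ka^2$ for $\sx\ge\sx_0$, and at most $1+C\ka^2$ elsewhere.

Let $\E=\E_0+c_*\E_w+C_*\E_y$. We fix $c_*$ small, so that \eqref{hardy} controls the region $\sx\le\sx_0$, and take $C_*$ large. Then $\E\approx\sum(1+\omega)|\mathbf W|^2$. With
\[
\mathcal D=\sum\Big[(1+\omega)|v|^2+\ka^2\omega W^2+C_*\omega\big(|v^y|^2+\ka Y^2\big)\Big],
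\]
we have shown that, for small $\ka$ and with constants independent of $C_*$,
\[
\begin{split}
\E'-\E+c\mathcal D\lesssim{}&\sum(1+\omega)|W||f^w+r^w|\\
&+\sum(1+C_*\omega)\Big[|Y||F^y|+|\mathbf F|(|v|+|\mathbf F|)+\ka^{4/3}|\mathbf W|(|\mathbf F|+\ob|v|)+|\mathbf W||v|^2\Big].
\end{split}
\]
We insert \eqref{f}, use $(1+\omega)\ob=\omega$, and apply Young's inequality.
\begin{itemize}
\item The term $\ka\omega|W||v^y|$ is absorbed by $\ka^2\omega W^2$ and $C_*\omega|v^y|^2$. This fixes $C_*$.
\item The terms $\ka\omega|Y||v|$, $\ka^{4/3}\omega|\mathbf W||v|$ and the cubic terms are absorbed for small $\ka$.
\item The terms containing $\sz$ leave $C\sum\omega\sz^2$, and the mirror term leaves $C\ka^2e^{-2\mu\alpha n}\E$.
\item The term $(1+\omega)|Y||r_1|$ is split against $\ka\omega Y^2$. Together with the squares of the residual, it leaves $C\ka^3\sum(\omega+\omega^{-1})\fh^2\lesssim\ka^2e^{-\tau/2}$.
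\item The terms $(1+\omega)|\mathbf W|(|r_2|+\ka^{4/3}|r_1|)$ are estimated by the Cauchy--Schwarz inequality.
\end{itemize}
The result is
\[
\E'-\E+\tfrac c2\mathcal D\lesssim\sum\omega\sz^2+\ka^2e^{-2\mu\alpha n}\E+\ka^2e^{-\tau/2}+\ka^{5/2}(1+\tau^{-1})e^{-\tau/4}\E^{1/2}.
\]
Summing in $n$ and using \eqref{boot} and Lemma \ref{resid}, we obtain $\sA\lesssim\ka^{-1/5}$.

\medskip
\emph{Step 2: the bound on $\sB$.} By symmetry it suffices to estimate $v^y$ on all of $\Z$. It satisfies
\[
(v^y_j)'=(1-\la)v_j^y+\la v^y_{j+1}-\la\Delta(r_1+\hat f)_j .
\]
Here $\hat f$ collects terms of size $\ka|v|+|v|^2+\ka\ob|\sz|+|r_2|$ on $j\ge0$, their reflections, and $-r_11_{j<0}$. The inequality $\|v\|^2_{\ell^\infty}\lesssim\|v\|_{\ell^2}\|\Delta v\|_{\ell^2}$ gives $\sum_{n,j}|v|^4\lesssim\sA\sB^3$. Hence
\[
\sum_{n,j}|\hat f|^2\lesssim\ka^2\sA^2+\sA\sB^3+\ka^2\sC^2+\ka^2\lesssim\ka^{3/2}.
\]
By \eqref{conv}, the principal part lowers $\sum(1+\ob)|v^y|^2$ by $c\sum\big(|\Delta v^y|^2+\ka e^{-\theta|\sx|}|v^y|^2\big)$. We sum by parts in the term containing $\hat f$, but not in the term containing $r_1$. This gives
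\[
\sB^2\lesssim\ka^{3/2}+\sum_{n,j}|\hat f|^2+\ka^{-1}\sum_{n,j}e^{\theta|\sx|}|\Delta r_1|^2\lesssim\ka^{3/2}+\ka^2|\log\ka| .
\]
Thus $\sB\lesssim\ka^{3/4}$.

\medskip
\emph{Step 3: the bound on $z$.} In \eqref{maxp} we have $d\lesssim|\Delta a|+|a||\Delta z|$. By \eqref{PhiB} and \eqref{tilde},
\[
\Pi\lesssim\big(|\Delta v|^2+\ka^2|v|^2+\ka^2\omega\sz^2\big)+\ka^3e^{-\theta|\sx|}.
\]
The sum of the bracket over all $n,j$ is $O(\ka^{7/5})$. For the last term, $C\ka^2/(1+\omega)$ is a supersolution of \eqref{maxp}, because $\xi$ decreases by $\alpha$ at each step and $\beta_\pm$ are small. The maximum principle gives $|\eta-1|\lesssim\ka^{7/5}$. By \eqref{eta} and Step 2, $|z|\lesssim\ka^{7/5}$.

\medskip
\emph{Step 4: the bound on $\sC$.} Let $\zeta=\eta(V)-\eta(\Phi)$, so that $|\zeta|\lesssim\ka^{4/3}$. The jumps of $V$ and $\Phi$ are $O(|\Delta v|+\ka^{4/3})$. Also $|\tilde a|+|a_\Phi|\le C\ep$, with $C$ independent of $q$. Hence \eqref{dH} yields
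\[
|\zeta'-\zeta|\le C_\gamma\ep|\zeta|+C|\Delta v||v|+C\big[\ka\fh|\Delta v|+\ka^{4/3}(|\zeta|+|v|+\ka\fh)\big],
\]
where $C_\gamma$ does not depend on $q$. At the wall, $\zeta_{-1}=\zeta_0+O(\ka^2)$, which adds a harmless source $O(\ka^3)$ at $j=0$.

We have $\ep\le\ka/q$ and $\omega'=e^{-\theta\ka\alpha}\omega$, and $\theta$ is absolute. If $q_0$ is large, the norm $(\sum_{j\ge0}\omega\zeta^2)^{1/2}$ therefore contracts by $1-c\ka$ at each step, apart from the sources. We measure $|\Delta v||v|$ in $\ell^1$ in time, and the other sources in $\ell^2$. Since $\sum_{n,j}\omega\fh^2\lesssim\ka^{-3}$, Young's convolution inequality gives
\[
\Big(\sum_{n,j}\omega\zeta^2\Big)^{1/2}\lesssim\ka^{-1/2}\big(\ka^{3/2}+\sA\sB\big)+\ka^{-1}\big(\ka\sB+\ka^{4/3}\sA+\ka^{5/6}\big)\lesssim\ka^{-1/6}.
\]
By \eqref{eta}, $|\sz|\lesssim|\zeta|+\ka^{7/10}|v|+\ka^2\fh$. Hence $\sC\lesssim\ka^{-1/6}$.

\medskip
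For small $\ka$, these four bounds close the induction. Finally, the flux difference in \eqref{l2} is $O(|v|+\ka\fh+\ka\ob|\sz|)$, which is square summable. \qed

\section{Strong vs. weak convergence}\label{S6}

Both $V_j^n$ and $\Phi(j-\alpha n)$ solve \eqref{scheme}, and their initial difference is summable over $j\ge0$. For any $L>0$, it follows that
\begin{equation}\label{L1}
h\sum_{0\le j\le L/h}\ \max_{n\le L/h}|V_j^n-\Phi(j-\alpha n)|\ \lesssim\ h+h\sum_{0\le j,n\le1+L/h}\big|\G(V)-\G(\Phi)\big|\ \to\ 0
\end{equation}
as $h\to0$. Indeed, by \eqref{l2} the last sum consists of $O(h^{-2})$ terms of a fixed square summable family, so it is $o(h^{-1})$.

For $x>\sigma t$, the rescaled profile converges to $U_+$. For $0<x<\sigma t$, it is exponentially close to the state with $m=0$, $E=E_-$ and density $\vr_j=1+D(j)$. Since $j=j\alpha+j\delta$, we have $D(j)=D(j\delta)$. Thus $\vr_j$ has period $q-1$ and runs through all values of $1+D$. Together with Propositions \ref{wake} and \ref{stab}, this leads to our main result.

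\begin{Theorem}\label{main}
Let $\gamma>1$, $\gamma\ne5/3$. There is $q_0$ such that for every integer $q\ge q_0$ there is $\sigma_q<1$ with the following property. For all but countably many $\sigma\in(\sigma_q,1)$, the Godunov solutions $U_h$ with the Riemann data \eqref{data} and the mesh ratio $\la=(1-1/q)/\sigma$ satisfy:
\begin{itemize}
\item \emph{Stability.} They exist for all $t\ge0$ and $h>0$, and $|U_h-U_-|\le C_q(1-\sigma)^{7/10}$. The Courant number never exceeds $1-\frac1{2q}$. The specific entropy never falls below its initial value.
\item \emph{Young measure.} As $h\to0$, the whole family generates the Young measure
\[
\mathcal V_{t,x}=\frac1{q-1}\sum_{i=1}^{q-1}\delta_{[\vr_i,\,0,\,E_-]}\quad\text{for }|x|<\sigma t,\qquad\mathcal V_{t,x}=\delta_{U(0,x)}\quad\text{for }|x|>\sigma t .
\]
The numbers $\vr_i$ have mean $1$ and are not all equal. The measure $\mathcal V$ is an entropy admissible measure--valued solution of \eqref{euler}.
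\item \emph{No strong convergence.} No sequence $U_{h_k}$ with $h_k\to0$ converges in measure on any subset of $\{|x|<\sigma t\}$ of positive measure. Moreover, $\liminf_{h\to0}h\,{\rm TV}(\vr_h(t))\ge ct$ for some $c>0$.
\item \emph{The limit is not a weak solution in entropy variables.} Let $S_h$ be the total entropy. The weak limit $[\vr,m,S]$ of $[\vr_h,m_h,S_h]$ satisfies
\[
\partial_tm+\partial_x\Big(\frac{m^2}\vr+p(\vr,S)\Big)=-\mathfrak R\,\partial_x1_{|x|<\sigma t}\qquad\text{with a constant }\mathfrak R>0 .
\]
\end{itemize}
\end{Theorem}

\begin{proof}
The first item follows from Proposition \ref{stab} and from $\Pi\ge0$ in \eqref{maxp}. The formula for $\mathcal V$ and the bound on the total variation follow from \eqref{L1} and symmetry. By Propositions \ref{exist} and \ref{wake}, $D$ has mean zero and does not vanish identically. Hence $\mathcal V_{t,x}$ is not a Dirac mass, which excludes convergence in measure.

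The averages of $U$ and $F(U)$ with respect to $\mathcal V$ agree with those of the exact solution, so $\mathcal V$ satisfies the conservation laws. Let $s=\frac1{\gamma-1}\log(p\vr^{-\gamma})$ be the specific entropy, and let $\chi$ be non--decreasing. The entropy inequality for $\vr\chi(s)$ reduces to the jump condition $\frac1{q-1}\sum_i\vr_i\chi(s_i)\ge\chi(s_+)$. It holds because $s_i\ge s_+$.

At fixed pressure, $S=\vr s$ is strictly concave in $\vr$. Between the shocks, the limit $S$ is therefore a constant smaller than $S(U_-)$. Since $p(\vr,S)=\vr^\gamma\exp((\gamma-1)S/\vr)$ increases with $S$, we get $\mathfrak R=1/\gamma-p(1,S)>0$.
\end{proof}

\begin{Remark}[$\mathcal K$-convergence]
By Balder's theorem \cite{Bal}, used as in \cite[Section 4]{FLSW}, every sequence $h\to0$ has a subsequence along which the Ces\`aro averages of $\delta_{U_h(t,x)}$ converge to $\mathcal V_{t,x}$ for a.e. $(t,x)$. In our example the $\mathcal K$-limit is thus independent of the subsequence, and the first variance of the density has a positive limit. The averages of $\vr_h,m_h,E_h$ converge to the exact Riemann solution. By Jensen's inequality, the averages of the entropy and of the temperature $p_h/\vr_h$ converge to wrong values everywhere between the shocks.
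\end{Remark}

\begin{Remark}
The normalization of $U_-$ is immaterial. By scaling, the theorem applies near any state at rest and for any prescribed mesh ratio, as long as the product of the mesh ratio and the sound speed equals $1-1/q$.
\end{Remark}

\section{Conclusion}

The CFL condition and the smallness of the data do not imply strong convergence of the Godunov method for the Euler system, even for a one--dimensional Riemann problem. Uniform bounds, positivity and the minimum entropy principle do not help, since all of them hold in our example. The Young measures in the convergence theory of \cite{FKMT,FLSW} therefore cannot, in general, be replaced by functions.

The result has limitations. It uses the vanishing of the velocity behind the shock, so it does not concern the purely upwind case of \cite{BJB}, in which all characteristic speeds are positive. The oscillations are small, $|\vr_i-1|\lesssim\ep^2/q$, and the proof gives no lower bound on their size. The value $\gamma=5/3$ is excluded only in Proposition \ref{wake}. We leave open this value, Courant numbers not of the form $1-1/q$ with $q$ large, and the velocity oscillations seen in Kelvin--Helmholtz computations.

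\begin{thebibliography}{99}\small

\bibitem{AR} M. Arora, P. L. Roe. On postshock oscillations due to shock capturing schemes in unsteady flows. \emph{J. Comput. Phys.} 130 (1997), 25--40.

\bibitem{Bal} E. J. Balder. Lectures on Young measure theory and its applications in economics. \emph{Rend. Istit. Mat. Univ. Trieste} 31, suppl. 1 (2000), 1--69.

\bibitem{Banks} J. W. Banks. A note on the convergence of the Godunov method for impact problems. arXiv:1204.6270.

\bibitem{Bia} S. Bianchini. BV solutions of the semidiscrete upwind scheme. \emph{Arch. Ration. Mech. Anal.} 167 (2003), 1--81.

\bibitem{BB} S. Bianchini, A. Bressan. Vanishing viscosity solutions of nonlinear hyperbolic systems. \emph{Ann. of Math.} 161 (2005), 223--342.

\bibitem{Bre} A. Bressan. One dimensional hyperbolic conservation laws: past and future. arXiv:2310.16707.

\bibitem{BJ} A. Bressan, H. K. Jenssen. On the convergence of Godunov scheme for nonlinear hyperbolic systems. \emph{Chinese Ann. Math. Ser. B} 21 (2000), 269--284.

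\bibitem{BJB} A. Bressan, H. K. Jenssen, P. Baiti. An instability of the Godunov scheme. \emph{Comm. Pure Appl. Math.} 59 (2006), 1604--1638.

\bibitem{DCL} X. Ding, G.-Q. Chen, P. Luo. Convergence of the fractional step Lax--Friedrichs scheme and Godunov scheme for the isentropic system of gas dynamics. \emph{Comm. Math. Phys.} 121 (1989), 63--84.

\bibitem{Ell} V. Elling. A possible counterexample to well posedness of entropy solutions and to Godunov scheme convergence. \emph{Math. Comp.} 75 (2006), 1721--1733.

\bibitem{FLSW} E. Feireisl, M. Luk\'a\v cov\'a-Medvi\v dov\'a, B. She, Y. Wang. Computing oscillatory solutions of the Euler system via $\mathcal K$-convergence. arXiv:1910.03161.

\bibitem{FKMT} U. S. Fjordholm, R. K\"appeli, S. Mishra, E. Tadmor. Construction of approximate entropy measure-valued solutions for hyperbolic systems of conservation laws. \emph{Found. Comput. Math.} 17 (2017), 763--827.

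\bibitem{Gli} J. Glimm. Solutions in the large for nonlinear hyperbolic systems of equations. \emph{Comm. Pure Appl. Math.} 18 (1965), 697--715.

\bibitem{God} S. K. Godunov. A difference method for numerical calculation of discontinuous solutions of the equations of hydrodynamics. \emph{Mat. Sb.} 47 (1959), 271--306.

\bibitem{Goo} J. Goodman. Nonlinear asymptotic stability of viscous shock profiles for conservation laws. \emph{Arch. Ration. Mech. Anal.} 95 (1986), 325--344.

\bibitem{GLS} G. Gripenberg, S.-O. Londen, O. Staffans. \emph{Volterra Integral and Functional Equations}. Cambridge University Press, 1990.

\bibitem{LT} R. J. LeVeque, B. Temple. Stability of Godunov's method for a class of $2\times2$ systems of conservation laws. \emph{Trans. Amer. Math. Soc.} 288 (1985), 115--123.

\bibitem{Lin} T. Lindvall. \emph{Lectures on the Coupling Method}. Wiley, 1992.

\bibitem{LX} J.-G. Liu, Z. Xin. Nonlinear stability of discrete shocks for systems of conservation laws. \emph{Arch. Ration. Mech. Anal.} 125 (1993), 217--256.

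\bibitem{LY} M. Luk\'a\v cov\'a-Medvi\v dov\'a, Y. Yuan. Convergence of first-order finite volume method based on exact Riemann solver for the complete compressible Euler equations. arXiv:2105.02165.

\bibitem{MR} A. Majda, J. Ralston. Discrete shock profiles for systems of conservation laws. \emph{Comm. Pure Appl. Math.} 32 (1979), 445--482.

\bibitem{MM} A. Matsumura, M. Mei. Convergence to travelling fronts of solutions of the $p$-system with viscosity in the presence of a boundary. \emph{Arch. Ration. Mech. Anal.} 146 (1999), 1--22.

\bibitem{Noh} W. F. Noh. Errors for calculations of strong shocks using an artificial viscosity and an artificial heat flux. \emph{J. Comput. Phys.} 72 (1987), 78--120.

\bibitem{Ser} D. Serre. Remarks about the discrete profiles of shock waves. \emph{Mat. Contemp.} 11 (1996), 153--170.

\end{thebibliography}

\end{document}
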